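\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\DeclareMathOperator{\ord}{ord}

\title{Symplectic isotopy of nodal spheres in rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a rational symplectic $4$-manifold, two homologous
nodal symplectic spheres with first Chern number at least $10$ are
isotopic. The bound depends neither on the manifold nor on the class.

The proof goes through the irreducibility of the corresponding spaces
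of algebraic curves. We obtain it by moving the blown-up points along
a cubic and comparing the ways in which the pieces of a reducible
curve can bubble.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
In \cite{Ba}, Barraud showed that a symplectic sphere in $\PP^2$ with
only positive nodes can be deformed to an algebraic curve. Rational
plane curves of given degree form an irreducible family, so the degree
is the only isotopy invariant of such a sphere. The analogous
irreducibility statement for del Pezzo surfaces was later established
by Testa \cite{Te}. Here we treat both questions for an arbitrary
number of blow-ups, in all classes whose first Chern number is at
least $10$.

\begin{notation}
The \emph{index} of a class $\beta$ is $e(\beta)=c_1(\beta)=-K\cdot\beta$.
A symplectic $4$-manifold is \emph{rational} if it is $S^2\times S^2$
or a symplectic blow-up of $\PP^2$ at $n\ge0$ points. A \emph{nodal
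symplectic sphere} is the image of a symplectic immersion of $S^2$
whose self-intersections are positive transverse double points.

For a smooth complex projective surface $X$, let $V_\beta(X)$ be the
closure in $\overline M_{0,0}(X,\beta)$ of the set of maps
$\PP^1\to X$ that are birational onto their image. We call $X$
\emph{admissible} if it is rational and all its rational curves have
positive index.
\end{notation}

Del Pezzo surfaces and all very general blow-ups of the plane are
admissible. The following theorem is proved in Section \ref{sec:symp}.

\begin{theorem}\label{thm:symp}
In a rational symplectic $4$-manifold, two homologous nodal symplectic
spheres of index at least $10$ are isotopic through nodal symplectic
spheres.
\end{theorem}

Most of the work goes into its algebraic counterpart.

\begin{theorem}\label{thm:alg}
If $X$ is admissible and $e(\beta)\ge10$, then $V_\beta(X)$ is
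irreducible or empty.
\end{theorem}

\begin{example}[Plane curves]
Rational plane curves of degree $d$ with multiplicities
$m_1,\dots,m_n$ at general points form at most one irreducible family
whenever $\sum m_i\le 3d-10$.
\end{example}

\begin{example}[Ten points]
Take ten points of multiplicity $3k+1$, and $d=10k+7$. The family is
non-empty by Lemma \ref{lem:exist}, and has dimension $10$ for every
$k$. It is irreducible, and it contains a representative of the only
isotopy class.
\end{example}

\begin{example}[Small index]
Theorem \ref{thm:alg} needs some lower bound, since twelve rational
cubics pass through eight general points. We do not expect $10$ to be
optimal, and we leave smaller indices open.
\end{example}

\subsection{Our method}
We place the points on a smooth cubic and let them move along it.
Rational curves of index $0$ appear along divisors of the parameter
space, which we call walls, and our curves may then break them off as
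bubbles. A wall is real if the new curve is a $(-2)$-curve $R$. This
is the degeneration studied by Abramovich and Bertram \cite{AB} and by
Vakil \cite{Va}. We show that if $V_{\beta-R}$ is irreducible, then at
most one component of $V_\beta$ bubbles there. This sets up an
induction on $\beta^2$.

The main point is that every component does bubble on some real wall.
Suppose that one does not. We break its curves into three pieces, of
indices $1$, $2$ and $7$, with the first two as small as possible. An
intersection-theoretic identity forces the first piece to bubble a
great deal. By minimality, no bubble can be handed over to the third
piece. This is only possible on walls whose class is extremely close
to the line spanned by that piece, and there are too few such classes.

\subsection{Background and difficulties}
The symplectic isotopy problem goes back to Gromov \cite{Gr}. For
curves of positive genus in $\PP^2$, see Shevchishin \cite{Sh},
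Siebert and Tian \cite{ST}, and the recent preprint \cite{Nod}. For
spheres the analysis is simple, thanks to automatic regularity
\cite{HLS,IS}, and Section \ref{sec:symp} follows the continuity
method of \cite{Gr,Ba}. The difficulty lies on the algebraic side.

Irreducibility is due to Harris \cite{Ha} for plane curves of any
genus. For rational curves on del Pezzo surfaces it is due to Testa
\cite{Te}, with complements in \cite{BLRT}. For any number of general
points, Greuel, Lossen and Shustin \cite{GLS} gave sufficient
conditions which bound the number of nodes from above.

Testa breaks a curve into pieces of small index, and these belong to
finitely many classes. From nine points on, such pieces have unbounded
degree. Moreover, curves of index $1$ are not known to be immersed
(compare \cite{GP}), and on most walls the bubbles are multiple covers
of singular curves. Our arguments require no description of either.

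Breaking curves into free pieces, and using the Stein factorization of
the evaluation map, are techniques from \cite{Te,LT,BLRT}. Identity
\eqref{eq:nodes} is a form of the divisor relations of \cite{Pa}.
Specializing the points to a cubic in order to control rational curves
is classical, see \cite{dF}.

\subsubsection*{Organization of the paper}
Section \ref{sec:basic} collects tools for breaking and gluing curves.
In Section \ref{sec:walls} we state two degeneration theorems, and in
Sections \ref{sec:main} and \ref{sec:symp} we deduce Theorems
\ref{thm:alg} and \ref{thm:symp} from them. The degeneration theorems
are proved in Section \ref{sec:proofs}. Section \ref{sec:rem} lists
some remaining questions.

\section{Rational curves on rational surfaces}\label{sec:basic}

\subsection{The Picard lattice}
We write classes on a blow-up of $\PP^2$ at $n\ge3$ points as
$\lambda=dH-\sum m_iE_i$, and call $d$ the \emph{degree}. The Weyl
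group $W$ is generated by the reflections in the \emph{simple roots}
$\alpha_0=H-E_1-E_2-E_3$ and $\alpha_i=E_i-E_{i+1}$. A class is
\emph{dominant} if $\lambda\cdot\alpha_i\ge0$ for all $i$ and
$m_n\ge0$. Equivalently, it is a non-negative combination of
\[
\omega_0=H,\quad \omega_1=H-E_1,\quad \omega_2=2H-E_1-E_2,\quad
\omega_j=3H-E_1-\dots-E_j\ \ (j\ge3).
\]
The $W$-conjugates of $E_n$ are called \emph{exceptional}, and those
of $H$ are called \emph{line classes}. We call a class \emph{nef} if
it is non-negative on all exceptional classes.

The following facts are standard, see \cite{Hb}. A class is nef if and
only if it has a dominant conjugate, which is then unique. An
exceptional class other than $E_n$ is negative on some simple root,
and is the sum of $E_{n-1}$ and simple roots. For very general points
of the plane or of a smooth cubic, the exceptional classes are those
of the $(-1)$-curves, and $W$ acts by changing the blow-down.

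\begin{lemma}\label{lem:line}
If $\lambda$ is dominant, $e(\lambda)\ge7$ and $d>m_1+m_2$, then
$\lambda-H$ is nef.
\end{lemma}
\begin{proof}
Write $\lambda=\sum b_j\omega_j$. We may assume $b_0=0$, so that
$m_3>0$. For $j=3,\dots,8$, the $(-1)$-curves on the blow-up at $j$
points have degree at most $c_j=1,1,2,2,3,6$, and multiplicities at
most $3$. Hence $\omega_j-H/c_j$ and $\omega_j-E_1/3$ are nef. Put
$G=b_1\omega_1+b_2\omega_2$.

If $G=0$, then $\sum_{j=3}^8(9-j)b_j\ge7$. This gives
$\sum b_j/c_j\ge1$, and we are done. If $G\ne0$, then $G-(H-E_1)$ is
nef, and we are done when $b_3+\dots+b_8\ge3$.

In the remaining case, let $j\ge3$ be minimal with $b_j>0$. If
$e(G+\omega_j)\le4$, then $j\ge7$ and $e(\lambda)\le6$. So
$G+\omega_j-H=G+\omega_2-E_3-\dots-E_j$ has index at least $2$. It is
the class of rational curves of an ample bidegree on
$\PP^1\times\PP^1$ through $j-2$ general points. These curves move, so
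the class is nef.
\end{proof}

\subsection{Components and their boundary}
A \emph{component} always means an irreducible component of some
$V_\beta(X)$, and we use the same letter for its class. We use three
standard facts, see \cite[Chapter II]{Ko}. Write $e=e(\beta)$.

\smallskip
(a) The space $\overline M_{0,0}(X,\beta)$ has dimension at least
$e-1$ everywhere, and is a local complete intersection where equality
holds. The general member of a moving family of rational curves is
unobstructed. So a component of index $e\ge2$ has dimension $e-1$, and
we call it \emph{free}. Its general member is immersed with normal
bundle $\mathcal O(e-2)$, misses any given finite set, and is
transverse to any given curve. Rational curves of index at most $1$ do
not move. Those of index $1$ are called \emph{rigid}.

(b) Suppose that $X$ has no rational curve of negative index. Cycles
of rational curves whose distinct components of positive index are
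$C_1,\dots,C_s$ depend on at most $\sum(e(C_i)-1)$ parameters. In a
family of cycles of dimension $e-1\ge1$, the general member therefore
has a single such component, of multiplicity one. In dimension
$e-2\ge1$ it has one or two, of multiplicity one. If there are two,
both are general in their components.

(c) The persistence of a node is given by one equation. Let $X$ be
admissible, and let a component $Z$ contain a stable map which is
birational onto its image and contracts nothing. Cut this map at a
node. By (b), there are components $U,U'$ containing the two halves
such that $Z$ contains a divisor formed by gluings of general members
of $U$ and $U'$.

\begin{notation}
We write $Z=U+U'$ when $Z$ contains such a \emph{boundary divisor}.
Here $U$ or $U'$ may be a rigid curve.
\end{notation}

Let $S\to T$ be a family of nodal rational curves over a smooth
complete curve, with smooth total space and general fibre. Let
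$f:S\to X$ have fibre class $\lambda$. If $v\cdot\lambda=0$, then
$f^*v$ is equivalent to a combination of components of fibres, which
gives
\begin{equation}\label{eq:nodes}
-\deg(f)\,v^2=-(f^*v)^2=\sum(v\cdot A)^2 .
\end{equation}
The sum runs over the nodes of the fibres, and $A$ is the class of
either side of the node.

For the rest of this subsection $X$ is admissible, unless stated
otherwise.

\begin{lemma}\label{lem:span}
Let $Z$ be free and $v\cdot Z=0$. Then $v$ is a linear combination of
$Z$ and of classes $U$ with $Z=U+U'$ and $v\cdot U\ne0$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:nodes} to the family through $e-2$ general points, and
polarize. This shows that $\deg(f)v+\sum(v\cdot A)A$ is orthogonal to
$Z^\perp$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $e(U)\ge3$. The members of $U$ through a general point form an
irreducible family. For any free $U'$ there is exactly one component
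$U+U'$. It contains every gluing of a member of $U$ and a member of
$U'$ at a transverse intersection point.
\end{lemma}
\begin{proof}
Take the Stein factorization of the evaluation map of $U$, and let
$\varphi:Y\to X$ be its minimal resolution. Write
$K_Y=\varphi^*K_X+N$. The curves lift to a family of curves $C$ on $Y$
of dimension $e(U)-1\ge2$. Thus $C^2>0$, and $N\cdot C=0$ by (a).

If $N\neq0$, the Hodge index theorem gives a component $G$ of $N$ with
$G^2<0$ and $N\cdot G<0$. By minimality of the resolution, $\varphi$
does not contract $G$. Some limit of the curves $C$ meets $G$, and
contains it because $C\cdot G=0$. So $\varphi(G)$ is rational, and
$\varphi^*K_X\cdot G<0$. Then $K_Y\cdot G\le-2$, contradicting
adjunction. Hence $\varphi$ is \'etale, so it is an isomorphism.

This proves the first statement. It follows that general gluings of
$U$ and $U'$ form an irreducible family of smooth points of the space
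of stable maps. Finally, a transverse intersection point persists when
both curves are made general.
\end{proof}

In particular, sums of free components are associative. If
$Z=(U_1+U_2)+U_3$ and $Y=U_2+U_3$, then $Z=U_1+Y$, because both
contain the same unobstructed chain of three curves.

\begin{lemma}\label{lem:slide}
Let $B$ be rigid and $U,U'$ free, with $B\cdot U>0$ and $B\cdot U'>0$.
Suppose that $Z$ contains a chain formed, in any order, by $B$ and
general members of $U$ and $U'$. Then $Z$ contains all such chains
with $B$ in the middle.
\end{lemma}
\begin{proof}
We may assume that $U'$ is an end of the chain. Then $Z=Y+U'$ with
$e(Y)\ge3$, and Lemma \ref{lem:sum} lets us reattach $U'$ at any
intersection point with $B$. Now do the same with $U$.
\end{proof}

A \emph{conic} is a fibre of a $\PP^1$-fibration. A class of index at
least $3$ is a \emph{section class} if it is nef and has intersection
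$1$ with a conic. Such a class is pulled back from $\PP^1\times\PP^1$
or from the blow-up of $\PP^2$ at one point.

\begin{lemma}\label{lem:break}
Suppose only that $X$ has no rational curve of negative index. Every
component $Z$ of index $e\ge4$ contains a stable map whose components
of positive index are two general free curves. If $F$ is a conic
disjoint from the rational curves of index $0$, and $Z\cdot F\ge2$,
then both curves can be chosen to meet $F$.
\end{lemma}
\begin{proof}
Consider the complete one-parameter family through $e-2$ general
points. By (b), each member has at most two components of positive
index, and those carrying one of the points are general free curves.
By Mori's bend-and-break, the first two points lie on different
components of some member.

Suppose that the second statement fails. Then each member has a unique
component which meets $F$ and carries a point. Contract the others to
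get a $\PP^1$-bundle $S\to T$. The fibration $|F|$ induces a rational
map $\phi:S\dashrightarrow\PP^1$. It is regular and constant, with
different values, along the sections $\sigma_1,\sigma_2$ given by the
first two points.

These sections are disjoint and orthogonal to the fibre class $\Phi$
of $\phi$. Hence they are numerically equivalent and of square zero,
and both $\Phi$ and $K_{S/T}$ are multiples of $\sigma_1$. So $\phi$
is constant on each component of the divisor of fibrewise
ramification. But the normal field of the family vanishes only at the
$e-2$ points, so it moves the branch values. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:three}
If $e(Z)\ge7$ and $Z$ is not a section class, then $Z=U+U'$ with both
indices at least $3$.
\end{lemma}
\begin{proof}
We may assume $Z=P+Y$ with $e(P)=2$. Break $Y=Y_1+Y_2$ with
$e(Y_2)\ge3$. Either $P^2>0$ or $P$ is a conic, so by Lemma
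\ref{lem:break} we can arrange $P\cdot Y_1>0$. Then $Z=(P+Y_1)+Y_2$.
\end{proof}

\begin{lemma}\label{lem:unique}
In index at least $5$, each boundary divisor lies in only one
component.
\end{lemma}
\begin{proof}
The divisor is generically unobstructed unless one piece is a rigid
curve $B$ with $B^2>0$. In that case, break the other piece into two
free curves. By Lemma \ref{lem:slide}, all components containing the
divisor contain one and the same chain with $B$ in the middle. Near
this chain, the space of stable maps is a local complete intersection.
It is smooth in codimension one, since its boundary divisors there
have two free pieces. So it is normal.
\end{proof}

\subsection{Reduction to points on a cubic}
Consider a family of surfaces $X_t$ over a disc $\Delta$, and a free
component $Z$ defined over the punctured disc. Let $\Z$ be the
normalization of its closure in the relative Chow variety.

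\smallskip
(d) The special fibre of $\Z$ has pure dimension $e-1$, and is
connected in codimension one. To see this, cut down to curves by
general hyperplanes and apply Zariski's connectedness theorem.

\begin{proposition}\label{prop:red}
It suffices to prove Theorem \ref{thm:alg} for $e(\beta)=10$ and for
blow-ups at very general points of a smooth cubic $\Gamma$.
\end{proposition}
\begin{proof}
On such a blow-up a rational curve $C$ has index $\Gamma\cdot C\ge0$.
Equality would give a linear relation between the points, so the
surface is admissible. If $e>10$, blow up $e-10$ further very general
points of $\Gamma$. Distinct components give distinct families through
these points.

Next, specialize very general points of the plane to very general
points of $\Gamma$. This shows that very general blow-ups are
admissible. By (b), the limit of each component contains the general
point of the irreducible special $V_\beta$. The relative space of
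stable maps is smooth there, so there is only one component.

Finally, an admissible surface other than $\PP^1\times\PP^1$ (for
which see \cite{Te}) is a blow-up of $\PP^2$ at distinct points.
Deform it to a very general one. Free curves deform, so the components
of $V_\beta(X)$ form the limit of a single component. By (d) and (b),
they are connected to each other through irreducible moving curves or
through boundary divisors. By (a) and Lemma \ref{lem:unique}, they
coincide.
\end{proof}

\section{Degenerations of anticanonical surfaces}\label{sec:walls}

\subsection{Walls and bubbles}
From now on $n\ge8$. Blowing up $p_1,\dots,p_n$ successively on the
strict transform of $\Gamma$ gives a smooth family of surfaces over
$\Gamma^n$. Let $X$ be its geometric generic fibre. Any finite set of
components on $X$ is defined over a finite normal cover
$M\to\Gamma^n$.

\begin{definition}[Walls]
A \emph{wall} is an irreducible component of the divisor in $\Gamma^n$
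where a non-zero class of index $0$ restricts trivially to $\Gamma$.
A \emph{degeneration} is a disc $\Delta\subset M$ through a very
general point above a wall, with very general nearby fibres. We denote
by $X_0$ the special fibre and by $t$ a local equation of the wall.
Orders of vanishing are normalized by $\ord t=1$.

On $X_0$ the classes trivial on $\Gamma$ form a group
$\mathbb Z\gamma$. We only consider walls carrying rational curves of
index $0$, and we choose $\gamma$ so that their classes are positive
multiples of it. The wall is \emph{real} if $\gamma^2<0$, and
\emph{imaginary} otherwise.
\end{definition}

On an imaginary wall, $\gamma$ has positive degree and is non-negative
on all curves. On a real wall there is a single curve $R$ of index
$0$, a $(-2)$-curve of class $\gamma$. Its coefficients in the basis
of simple roots are the numbers $\omega_j\cdot R\ge0$, so
$\lambda\cdot R\ge0$ for dominant $\lambda$. Reflections in simple
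roots other than $R$ are realized by changing the blow-down of $X_0$.
Applying them to lower these coefficients shows that $R$ is conjugate
to a simple root.

\begin{definition}[Bubbles]
A \emph{general limit} of a free component $Z$ is a limit stable map
lying over a general point of a component of the special fibre of
$\Z$. By (b), it consists of a general free curve $C$ on $X_0$, its
\emph{main component}, and of trees of index $0$ attached to $C$, its
\emph{bubbles}. The limit of a rigid curve has the same shape, with a
rigid main component.

A point of $C$ has \emph{size} $k$ if it carries a bubble of class
$k\gamma$, and size $0$ if it carries none. We say that $Z$
\emph{bubbles along} $\Delta$ if some general limit has a bubble.
\end{definition}

A node $\varepsilon$ of such a limit cuts off a tree of class
$k_\varepsilon\gamma$ from the main component. Let $\ell_\varepsilon$
be the order of its smoothing parameter. For a rigid curve $B$ we put
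\[
\delta(B)=\sum_\varepsilon k_\varepsilon^2\,\ell_\varepsilon .
\]

\subsection{Two degeneration theorems}
The proofs of the next two statements are postponed to Section
\ref{sec:proofs}. Part (1) of the first is the geometric content of
the Abramovich--Bertram formula.

\begin{theorem}[Real walls]\label{thm:real}
Fix a degeneration $\Delta$ to a real wall.
\begin{enumerate}
\item Let $C$ be a general free curve on $X_0$, and $A\subset C\cap R$.
Attach a copy of $R$ at each point of $A$. The result is a general
limit of a unique component $V(C,A)$, and every general limit has this
form.
\item If $C$ is a smoothing of $C_1\cup C_2$ at an intersection point,
then $V(C,A_1\cup A_2)=V(C_1,A_1)+V(C_2,A_2)$. In index at least $5$,
this sum does not change when a point is removed from $A_1$ and a
point is added to $A_2$.
\item Let $e(Z)\ge5$. Suppose that some limit of $Z$ consists of a
rigid curve and a general free curve glued to each other, with at
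least one bubble attached. Then $Z$ bubbles along $\Delta$.
\item If $e(\beta)=10$, $\beta\cdot R\ge0$, and $V_{\beta-R}(X)$ is
irreducible or empty, then at most one component of $V_\beta(X)$
bubbles along $\Delta$.
\end{enumerate}
\end{theorem}

Note that $V(C,A)\cdot R$ is the number of points of $C\cap R$ outside
$A$, minus $|A|$. In particular, a free component which is negative on
$R$ bubbles.

\begin{theorem}[Imaginary walls]\label{thm:imag}
Fix a degeneration to an imaginary wall.
\begin{enumerate}
\item Let $P,V$ be free with $e(V)\ge3$. Suppose that general limits
of $P$ and $V$ have points of respective sizes $k>k'$ on the same
rational curve of index $0$. Then $P+V=P'+V'$, where $P'$ has class
$P-j\gamma$ for some $j>0$.
\item Let $B$ be rigid. Let $P$ have index $2$ and a general limit
whose sizes are at most $\mu$, and assume $\gamma^2>0$ or $\mu=0$.
Suppose that each gluing of $B$ with a general member of $P$ lies in a
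component which has no boundary divisor with rigid piece of class
$B-j\gamma$, $j>0$. Then
\[
\delta(B)\le2\mu^2\deg B .
\]
\end{enumerate}
\end{theorem}

\section{Irreducibility}\label{sec:main}

\subsection{Existence of curves and small pieces}

\begin{lemma}\label{lem:exist}
Every nef class of odd index $e\ge3$ is the class of a component on $X$.
\end{lemma}
\begin{proof}
Let $\lambda$ be dominant with exactly $k$ non-zero multiplicities. If
$k\le2$, smooth a union of lines and conics containing at least one
line. For $k\ge3$ we work in the lattice of the first $k$ points, by
induction on $\lambda^2$. The class $\lambda-m_3\omega_k$ is a sum of
classes $H$, $H-E_i$ and $E_i$. Hence $\lambda^2\ge m_3e\ge3$.

We claim that $\lambda-\alpha$ is nef for some simple root $\alpha$.
If $\lambda$ is positive on all of them, then $\lambda-\alpha_{k-1}$
is dominant. Otherwise take $\alpha$ with $\lambda\cdot\alpha=0$. Let
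$E$ be exceptional, and put $j=\alpha\cdot E$. We have
$\lambda\cdot E\ge m_k\ge1$. If $j\ge2$, the Hodge index theorem
applied to $2E+j\alpha$ gives
\[
4(\lambda\cdot E)^2\ge\lambda^2(2j^2-4)>4(j-1)^2 .
\]
So $\lambda\cdot E\ge j$ in all cases, which proves the claim.

By induction there is a component $V(C,A)$ of class $\lambda-\alpha$,
with respect to the wall of $\alpha$. Since
$(\lambda-\alpha)\cdot\alpha>0$, we can add a point to $A$.
\end{proof}

Until the end of Section \ref{sec:main}, $\beta$ is dominant with
$e(\beta)=10$ and $m_n\ge1$, and $Z$ is a component of $V_\beta(X)$.
We call a component \emph{small} if its index is at least $3$ and its
dominant conjugate has $m_{n-1}=0$.

\begin{lemma}\label{lem:small}
If $Z=U+U'$ with $U$ small and $U'$ free, then $Z$ bubbles along every
degeneration to the wall of $\alpha_{n-1}$.
\end{lemma}
\begin{proof}
If $U\cdot\alpha=-j<0$ for a simple root $\alpha$, then
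$U'\cdot\alpha\ge j$. By Theorem \ref{thm:real}(2) we can move $j$
bubbles from $U$ to $U'$, which reflects the class of $U$. So we may
assume that $U$ is dominant, hence orthogonal to $E_{n-1}$ and $E_n$.

The members of $U$ through $p_n$ give $U=U^-+E_n$ with $U^-$ free.
Since $U'\cdot E_n>0$, we can attach $U'$ to $E_n$. This gives
$Z=U^-+U''$. As $U^-\cdot\alpha_{n-1}=-1$, the component $U^-$
bubbles, and so does $Z$ by Theorem \ref{thm:real}(2).
\end{proof}

\subsection{Every component bubbles on a real wall}

\begin{proposition}\label{prop:bubble}
The component $Z$ bubbles along some degeneration to a real wall.
\end{proposition}
\begin{proof}
Suppose not, and let $Z=U+U'$ with both pieces free. By Theorem
\ref{thm:real}(2), $U$ bubbles on no real wall, so it is dominant. If
$e(U)\ge3$, then $U$ is not small by Lemma \ref{lem:small}, so
$U\cdot E_{n-1}>0$. A rigid curve orthogonal to $U$ is a $(-1)$-curve,
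by the Hodge index theorem. Therefore:
\begin{equation}\label{eq:meets}
\text{if $e(U)\ge3$, then $U$ meets every rigid curve of class other than $E_n$.}
\end{equation}
This also applies to rigid curves on a wall, since $(-1)$-curves
deform.

\smallskip
\emph{Step 1: a minimal decomposition.}
We first find a piece of index $3$. Since $m_3>0$, the class $\beta$
is not a section class, so Lemma \ref{lem:three} applies. If the two
indices are odd, break one piece repeatedly, adding the even part to
the other piece each time.

If the indices are $4$ and $6$, break the second piece. Either odd
indices appear, or $Z=U+P+U'$ with indices $4,2,4$. By Lemma
\ref{lem:span}, $P=B+B'$ with neither curve equal to $E_n$. By
\eqref{eq:meets} we can attach $U$ to $B$ and $U'$ to $B'$, which
gives indices $5$ and $5$.

So we can choose $Z=U+V$ with $e(U)=3$ and $\deg U$ minimal. By Lemma
\ref{lem:span}, we have $U=B+P$ with $B$ rigid and different from
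$E_{n-1}$ and $E_n$. Among all such decompositions of $Z$ with this
degree of $U$, choose one with $\deg B$ minimal.

\smallskip
\emph{Step 2: real walls.}
Suppose that $B$ has a bubble on a real wall, with main component
$B_0$ of class other than $E_n$. A general limit $C$ of $V$ has no
bubble, so it meets $B_0$ by \eqref{eq:meets}. Attach $V$ to $B$ at a
point tending to $B_0\cap C$. Then $Z=P+Y$, where $Y$ bubbles by
Theorem \ref{thm:real}(3). This is a contradiction.

So $B$ has bubbles only on real walls with $\gamma$ proportional to
$B-E_n$. If $B\cdot\alpha<0$ for a simple root $\alpha$, then
$B=E_n+k\alpha$ with $k>0$, and $B^2\ge-1$ forces $B=E_{n-1}$. Hence
$B$ is non-negative on all simple roots. It is not exceptional, so it
is dominant and $B^2>0$.

\smallskip
\emph{Step 3: imaginary walls.}
Fix a degeneration to an imaginary wall and a general limit of $P$.
Let $\mu$ be its largest size. Suppose that $\mu\ge1$, and that this
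size is attained on the curve $R$ of index $0$.

We claim that in a general limit of $V$, all points on $R$ have size
at least $\mu$. Otherwise $P+V=P'+V'$ as in Theorem
\ref{thm:imag}(1). Since $Z=B+(P+V)$, Lemma \ref{lem:slide} gives a
chain $P',B,V'$ in $Z$. Then $Z=U'+V'$ with $U'$ of class $U-j\gamma$,
contradicting the minimality of $U$.

Let $C$ be the main component of this limit of $V$. Write
$V=C+\kappa\gamma$ and $r=C\cdot\gamma$. We have $C^2>0$ and $r\ge1$,
and the claim gives $\kappa\ge\mu r$. Let
$Q(x)=(x\cdot V)^2/V^2-x^2$. This is the squared length of the
projection of $x$ to the negative definite space $V^\perp$. Then
\begin{equation}\label{eq:close}
Q(\gamma)=\frac{r^2-C^2\gamma^2}{C^2+2\kappa r+\kappa^2\gamma^2}
<\frac1{\mu(2+\gamma^2)} .
\end{equation}

Call $\gamma$ \emph{close} if $\mu\ge1$ for some degeneration with
generator $\gamma$. If $\gamma$ and $\gamma'$ are close and have the
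same square, then
\[
\gamma\cdot\gamma'\le
\sqrt{(\gamma^2+Q(\gamma))(\gamma^2+Q(\gamma'))}+\sqrt{Q(\gamma)Q(\gamma')}
<\gamma^2+1 .
\]
By the Hodge index theorem they are proportional. So there is at most
one close class of each positive square, and those of square zero are
multiples of a single class $\gamma_0$. We put $\gamma_0=0$ if there
are none.

By Lemma \ref{lem:slide}, every gluing of $B$ with a general member of
$P$ lies in a component $U'$ with $Z=U'+V$. By the minimality of $B$,
Theorem \ref{thm:imag}(2) therefore gives
\begin{equation}\label{eq:delta}
\delta(B)\le2\mu^2\deg B ,
\end{equation}
unless $\gamma$ is proportional to $\gamma_0$, $B-E_{n-1}$ or $B-E_n$.
Apart from these exceptions, $B$ has bubbles only when $\gamma$ is
close.

\smallskip
\emph{Step 4: moving the points.}
From now on write $B=dH-\sum m_iE_i$, and $|x|^2=-x^2$. Choose a
non-zero class $v$ in the span of $H,E_1,E_2$, orthogonal to $B$ and
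$V$. Let $w=\sum_{i\ge3}w_iE_i$ be an integral class orthogonal to $V$
and $\gamma_0$. For very general $p$, consider the curve
\[
\Gamma\to\Gamma^n,\qquad
\tau\mapsto(p_1,\ p_2,\ p_3+w_3\tau,\ \dots,\ p_n+w_n\tau).
\]
It meets the walls with generator $\gamma$ in at most
$(w\cdot\gamma)^2$ points, transversally and at very general points.

After a base change of some degree $N$, the curve $B$ gives a
semistable family $S$. It has a map $f$ to the fixed blow-up of
$\PP^2$ at $p_1,p_2$. On $S$, intersect the relation
$3H=\Gamma+\sum E_i$ with $H$. The product $H\cdot\Gamma$ is
non-negative. The product $H\cdot E_i$ equals $3Nm_iw_i^2$, because
$H$ has degree $3w_i^2$ on the $i$th moving point. Hence
$\deg f\ge N\sum m_iw_i^2$.

Now apply \eqref{eq:nodes}. The real walls of Step 2 and the
exceptions of Step 3 contribute nothing, since there
$v\cdot\gamma=0$ or $w\cdot\gamma=0$. Let $\mu_\gamma$ be the largest
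value of $\mu$ for the generator $\gamma$. By \eqref{eq:delta},
\[
|v|^2\sum m_iw_i^2\le
2d\sum_\gamma\mu_\gamma^2\,(v\cdot\gamma)^2(w\cdot\gamma)^2 ,
\]
where $\gamma$ runs over the close classes of positive square.

Divide by $|v|^2|w|^2$, and sum over an orthogonal basis of the
allowed classes $w$. They form a subspace of codimension at most $2$
in the span of $E_3,\dots,E_n$. So the left side becomes at least
$m_5+\dots+m_n$. On the right, both $(v\cdot\gamma)^2/|v|^2$ and
$\sum_w(w\cdot\gamma)^2/|w|^2$ are at most $Q(\gamma)$. The squares
$\gamma^2$ are even and distinct, so \eqref{eq:close} yields
\[
m_5+\dots+m_n\le2d\sum_{j\ge1}\frac1{(2+2j)^2}<\frac d3 .
\]
But $B$ is dominant of index $1$, so $m_1+\dots+m_4\le4d/3$ and
$m_5+\dots+m_n\ge5d/3-1$. This is impossible for $d\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}
By Proposition \ref{prop:red} we may work on $X$ with $e(\beta)=10$.
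We use induction on $\beta^2$, for all $n$ at once. If $V_\beta(X)$ is
non-empty, we may take $\beta$ dominant and discard the points of
multiplicity $0$. If at most seven points remain, the statement is
Testa's theorem that $V_\beta$ is irreducible or empty on a del Pezzo
surface of degree at least $2$ \cite{Te}. So let $n\ge8$ and $m_n\ge1$.

By Proposition \ref{prop:bubble}, a component $Z$ bubbles along some
degeneration $\Delta$, with $(-2)$-curve $R$. Then $\beta'=\beta-R$ is
the class of a free component, and $\beta'\cdot R\ge2$. Since
$\beta'^2<\beta^2$, Theorem \ref{thm:real}(4) shows that $Z$ is the
only component bubbling along $\Delta$. We now construct such a
component with a small piece. Let $d',m_i'$ be the degree and the
multiplicities of the dominant conjugate of $\beta'$.

Suppose that $d'>m_1'+m_2'$. A dominant class with $d=m_1+m_2$ has
even index, so Lemma \ref{lem:line} applies twice. It gives
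$\beta'=L+L'+G$, with $L,L'$ line classes and $G$ nef. One of the
three summands is positive on $R$, and we may assume that it is $L'$
or $G$. Adding $R$ to this summand keeps it nef, since the result lies
between the summand and its reflection.

So $\lambda=\beta'-L$ and $\lambda+R$ are nef of index $7$, and both
are classes of components by Lemma \ref{lem:exist}. Some component
$U'$ of class $\lambda+R$ bubbles along $\Delta$. Indeed, if
$\lambda\cdot R>0$ we add a point to $A$ in a component $V(C,A)$ of
class $\lambda$, and otherwise $(\lambda+R)\cdot R<0$. Then $L+U'$
bubbles.

Suppose that $d'=m_1'+m_2'$. Then $\beta'=aF+bF'$, where $F,F'$ are
the rulings of a blow-down to $\PP^1\times\PP^1$, and $(a,b)$ is
$(3,2)$ or $(4,1)$. The equations $R^2=-2$ and $e(R)=0$ have no
solution with $F\cdot R\le0$ and $F'\cdot R\ge2$. So some ruling $F''$
with coefficient at least $2$ is positive on $R$. The class
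$\beta'-F''$ is small, and its sum with $V(F'',\{x\})$ bubbles, for
any $x\in F''\cap R$.

In both cases $Z$ has a small piece. By Lemma \ref{lem:small}, all
components of $V_\beta(X)$ therefore bubble along one fixed
degeneration to the wall of $\alpha_{n-1}$. By induction and Theorem
\ref{thm:real}(4), there is only one. \qed

\section{Proof of Theorem \ref{thm:symp}}\label{sec:symp}
We use compactness, generic transversality and gluing for
$J$-holomorphic spheres \cite{MS}. We also use automatic regularity
\cite{HLS,IS}, in the following form. Take a simple sphere of index
$e$ whose differential has $\kappa$ zeros, and constrain it at $j$
immersed points. It is regular for every $J$, provided that
$j+\kappa\le e-1$.

Let $\beta$ have index $e\ge10$. Let $J$ be tamed by a form
deformation equivalent to the given form $\omega$, and let $q$ be a
tuple of $e-2$ points. Denote by $\M(J,q)$ the compact space of stable
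maps of class $\beta$ with $e-2$ marked points sent to $q$.

\begin{lemma}\label{lem:conn}
For generic $(J,q)$, the space $\M(J,q)$ is connected.
\end{lemma}
\begin{proof}
Along a generic path $(J_s,q_s)$, a simple sphere through $j$ of the
points has index at least $j+1$. If equality holds, it is immersed,
and two such spheres meet transversally. If its index is $j+2$, its
differential has at most one zero, away from the marked points.

As in (b), a member of $\M(J_s,q_s)$ is then a simple sphere or a
union of two simple spheres. It is regular for $J_s$ in either case.
So these spaces form a compact $3$-manifold which is locally a product
over the interval. The number of components of a generic $\M(J,q)$ is
therefore constant.

Among the allowed structures is the complex structure $J_*$ of a very
general blow-up of $\PP^2$, or of $\PP^1\times\PP^1$. Choose very
general points $q_*$ and one more point $x$. Apply Theorem
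\ref{thm:alg}, and then Lemma \ref{lem:sum} after blowing up each
point of $q_*$ in turn. This shows that the immersed curves in
$\M(J_*,q_*)$ form a connected set. By (b), finitely many members pass
through $x$, all of them immersed. Join them by paths of immersed
curves.

For generic $(J,q)$ near $(J_*,q_*)$, these paths persist, and by
compactness they still join all the members through $x$. It remains to
see that each component of $\M(J,q)$ has a member through $x$. The
union of its members is closed. By automatic regularity, this union is
open away from the finitely many members that are reducible or not
immersed. These do not disconnect the manifold, so the union is
everything.
\end{proof}

Let $C_0,C_1$ be nodal symplectic spheres of class $\beta$. Since
their nodes are positive, $C_i$ is holomorphic for some $J_i$ tamed by
$\omega$. After a small isotopy, we may assume that $J_i$ and a tuple
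$q_i$ of points of $C_i$ are generic. Join these data by a generic
path, with all $J_s$ tamed by $\omega$.

By Lemma \ref{lem:conn}, the union of the spaces $\M(J_s,q_s)$ is a
connected $3$-manifold. Reducible curves, and curves with a critical
point, a tangency or a triple point, occur in real codimension $2$. A
path from $C_0$ to $C_1$ avoiding them is the required isotopy. \qed

\section{Proofs of the degeneration theorems}\label{sec:proofs}

\subsection{The proof of Theorem \ref{thm:real}}
In this subsection $E_1,E_2$ denote any two orthogonal exceptional
classes with $R=E_1-E_2$. Contracting them gives surfaces $Y_t$, with
points $p_1(t),p_2(t)\in\Gamma$ which collide at a point $p$ when
$t=0$. Fix a class $\beta$ of index $e$, and put $m_i=\beta\cdot E_i$.

\begin{definition}[Labelled curves]
A \emph{labelled curve} consists of the following data:
\begin{itemize}
\item a genus $0$ stable map $g$ to $Y_t$ in the image class of
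$\beta$, birational onto its image and with at most two components,
such that $g^{-1}(\Gamma)$ is curvilinear;
\item subschemes $D_1\subset D\subset g^{-1}(\Gamma)$ of lengths $m_1$
and $m_1+m_2$, such that $D_1$ maps to $p_1(t)$ and its residual $D_2$
in $D$ maps to $p_2(t)$.
\end{itemize}
Points of $D_i$ have \emph{label} $i$, and the other points of
$g^{-1}(\Gamma)$ have label $0$. We denote by $\Q\to\Delta$ the space
of labelled curves.
\end{definition}

Locally in families, $g^{-1}(\Gamma)$ is defined by a monic polynomial
in one variable, and the subschemes amount to a factorization of it.
The incidence conditions are $m_1+m_2$ equations. So every component
of $\Q$ has dimension at least $e$.

On the other hand, $D$ maps into the divisor $p_1+p_2$ of $\Gamma$.
The length of a subscheme of a nodal curve is at most the length of
its pullback to the normalization, with equality only for Cartier
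divisors. Hence the strict transform of $g$ on $X_t$ has index at most
$e$. By (b), $\Q$ is thus a local complete intersection of dimension
$e$, with fibres of dimension $e-1$. Its irreducible components
correspond to those of $V_\beta(X)$.

Call a labelled curve \emph{simple} if $g$ is an immersion of $\PP^1$
and each branch meeting $D$ is of one of two kinds: transverse to
$\Gamma$, or simply tangent to $\Gamma$ with both labels $1$ and $2$.
The tangent space to the fibre of $\Q$ is then
$H^0(N_g(-D))=H^0(\mathcal O(e-2))$, so $\Q\to\Delta$ is smooth there.
The same holds for two simple curves of index at least $2$ glued
transversally away from $\Gamma$.

A general point of the special fibre comes from a general free curve
$C$ of index $e$ on $X_0$. Its branches meeting $E_2$ are tangent to
$\Gamma$ and carry both labels. Its branches meeting $R$ are
transverse, and carry label $1$ or $2$ arbitrarily. Let $A$ be the set
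of those with label $2$. Intersecting with $E_2$ shows that the limit
stable map to $X_0$ has one copy of $R$ at each point of $A$, and no
other bubble. Smoothness now proves (1) and the first half of (2).

\begin{lemma}\label{lem:one}
If $e\ge5$, every point of $\Q$ lies on only one component.
\end{lemma}
\begin{proof}
A local complete intersection is locally connected in codimension one
\cite{Ht}, so it suffices to consider general points of divisors.
Those of the special fibre are smooth. For $t\ne0$, the strict
transform has index $e-1$ or $e$, by (b). In the first case it is a
general irreducible curve, hence simple. In the second case $g$ lifts
to $X_t$, as an irreducible moving curve or as a general point of a
boundary divisor. We conclude by (a) and Lemma \ref{lem:unique}.
\end{proof}

The next lemma contains the second half of (2).

\begin{lemma}\label{lem:swap}
Take two simple labelled curves on $Y_0$ whose strict transforms are
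general free curves. Let $U,U'$ be their components, and assume
$e(U)+e(U')\ge5$. Then $U+U'$ does not change when we exchange the
labels of two transverse branches at $p$, one on each curve.
\end{lemma}
\begin{proof}
We may assume that the labels differ. On nearby general curves the two
branches meet transversally at one point, different from $p_1$ and
$p_2$. Glue there and let $t\to0$. The limit has a node over $p$, at
which $g^{-1}(\Gamma)$ is curvilinear of length $2$. It is the same
labelled curve before and after the exchange. Apply Lemma
\ref{lem:one}.
\end{proof}

\begin{lemma}\label{lem:relabel}
Let $(g,D_1,D)$ lie in the special fibre. Put $D_1^+=D\cap g^{-1}(p)$,
and let its length be $m_1+k$. Then this point lies on a component
$V(C,A)$ with $|A|=k$, where $C$ can be chosen to depend only on
$(g,D)$.
\end{lemma}
\begin{proof}
The triple $(g,D_1^+,D)$ is a labelled curve for the class $\beta-kR$.
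It is a limit of general points $(C,A_0)$ of the special fibre. The
length of $D\cap g^{-1}(p)$ is upper semicontinuous, so $A_0$ is
empty. Hence $C\cap R$ tends to $D_1^+-D_2^+$. Since
$D_2^+\subset D_1\subset D_1^+$, some subset $A$ of $C\cap R$ tends to
$D_1^+-D_1$.
\end{proof}

To prove (3), choose the pair $E_1,E_2$ so that $E_2$ is not the rigid
curve in the statement. The given limit then defines a labelled curve
with $D=g^{-1}(2p)$. Here $k$ is the total size of the bubbles, so
Lemmas \ref{lem:one} and \ref{lem:relabel} show that $Z$ bubbles.

\begin{lemma}\label{lem:key}
If $e=10$, then $V(C,A)$ depends only on $C$ and $|A|$.
\end{lemma}
\begin{proof}
We may assume that $C$ meets $R$. If $C$ is a section of a conic
fibration, it moves in a complete linear system which is birational on
$R$. The monodromy on $C\cap R$ is then the full symmetric group, by
uniform position. So assume that $C$ is not such a section.

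Degenerate $C$ to two general free curves $C_1,C_2$ by Lemma
\ref{lem:break}. They are joined either directly or through $R$. In
both cases the limit on $Y_0$ is a labelled curve. The divisor of $\Q$
where its node persists dominates $\Delta$, by (b). So for each $A$
there are $A_1,A_2$ with
\[
V(C,A)=V(C_1,A_1)+V(C_2,A_2).
\]
If both $C_i$ meet $R$, we are done by Lemma \ref{lem:swap}.

Suppose that $C_2$ misses $R$. If $e(C_1)\ge4$, break $C_1$ in the
same way into two curves which both meet $C_2$. Keep one that meets
$R$ as the new $C_1$, and smooth the other together with $C_2$. By
associativity the displayed formula still holds. Repeating this, we
may assume that $e(C_1)\le3$, and that $Y=V(C_2,\emptyset)$ is
orthogonal to $R$ and has index at least $7$.

We claim that $Y$ equals, or has as a piece with free complement, a
component $U$ of index at least $3$ such that one of the following
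holds:
\begin{itemize}
\item[(i)] $U\cdot R\ne0$;
\item[(ii)] $R$ is the difference of two disjoint $(-1)$-curves
orthogonal to $U$.
\end{itemize}
Suppose first that $Y$ is a section class. Then $Y^\perp$ is the
orthogonal sum of the contracted $(-1)$-curves and of a class of
square $-Y^2\le-5$. So (ii) holds for $U=Y$.

Otherwise write $Y=P+U$ by Lemma \ref{lem:three}. We may assume that
both pieces are orthogonal to $R$. Consider the decompositions
$P=B+P'$ with $B\cdot R\ne0$ and $P'$ free. If some such $B$ meets
$U$, attach $U$ to it. This writes $Y$ as a sum of two free pieces not
orthogonal to $R$, and (i) holds for one of them. If none does, these
$B$ are disjoint $(-1)$-curves orthogonal to $U$. By Lemma
\ref{lem:span}, $R$ is a combination of them and of $P$. Intersecting
with $U$ shows that $P$ does not occur, which gives (ii).

In case (i), a general limit of $U$ has a transverse branch at $p$. In
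case (ii), take the two $(-1)$-curves as $E_1,E_2$. A general member
of $U$ on $Y_0$ through $p$ then has a transverse branch with label
$0$, and its strict transform is free. In both cases, exchanges with
this branch realize any permutation of the labels on $C_1\cap R$ and
restore the label of the branch. By Lemma \ref{lem:swap},
$V(C_1,A_1)+U$ depends only on $|A_1|$. By associativity, so does
$V(C_1,A_1)+Y$.
\end{proof}

We now prove (4). A general limit $(C,A)$ of $V_{\beta-R}$ has a point
$x\in C\cap R$ outside $A$, because $(\beta-R)\cdot R>0$. By Lemma
\ref{lem:key}, the component $V(C,A\cup\{x\})$ does not depend on $x$.
Every bubbling component of $V_\beta$ arises in this way. By (d), it
suffices to compare two components of the special fibre of $\Z$, for
$Z=V_{\beta-R}$, which meet in codimension one.

Let $z$ be a general point of their intersection. By (b), its cycle
has at most two components of positive index. If there are two, one is
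a general free curve, so $g^{-1}(\Gamma)$ is curvilinear even if they
are joined through $R$. Thus only finitely many stable maps to $Y_0$
with subschemes lie over this cycle, and all are labelled curves.
Since $\Z$ is normal, it maps to $\Q$ near $z$.

So the two general limits specialize to a common labelled curve
$(g,D_1,D)$. Adding $x$ to $A$ changes $D_1$, but not $(g,D)$. By
Lemmas \ref{lem:one}, \ref{lem:relabel} and \ref{lem:key}, the two
resulting components of $V_\beta$ are equal. \qed

\subsection{The proof of Theorem \ref{thm:imag}}
We regard the dual graph of a limit as a tree rooted at the main
component, in which the edge $\varepsilon$ has length
$\ell_\varepsilon$. A point $y$ of the curve, with Puiseux series as
coordinates, retracts to a point of this tree. Let $h(y)$ be the
integral of $k_\varepsilon$ along the path from the root to that
point. If the vertex $\nu$ of a bubble has class $w_\nu\gamma$, then
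\begin{equation}\label{eq:h}
\delta(B)=\sum_\nu w_\nu h(\nu)\le\deg B\cdot\max h .
\end{equation}

\begin{lemma}\label{lem:length}
All edges have length at most $1$. Consequently, a bubble of size at
most $\mu$ has depth at most $\mu$, and $h\le\mu(\mu+1)/2$ on it.
\end{lemma}
\begin{proof}
Modulo the smoothing parameter of $\varepsilon$, the tree beyond
$\varepsilon$ is a flat family of curves whose image misses $\Gamma$.
The determinant of the derived direct image of its structure sheaf is
a line bundle which is trivial away from that image \cite{KM}. It
equals $\mathcal O(k_\varepsilon\gamma)$, since
$H^1(X_0,\mathcal O)=0$. So $\mathcal O(k_\varepsilon\gamma)|_\Gamma$
is trivial modulo the smoothing parameter, which therefore divides
$t$. Finally, $k_\varepsilon$ decreases strictly along each path from
the root, by stability.
\end{proof}

Consider a boundary divisor of a component $Z=U_1+U_2$ of index at
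least $3$. Let $z$ be a limit cycle of this divisor in which the two
pieces have irreducible, distinct main components $C_1,C_2$. Cut out
two general points $a_i,a_i'$ of $C_i$ by transversal discs. They
define points on all nearby cycles. Let $\mathcal A$ be a general
relatively very ample divisor.

On a nearby member $B_1\cup B_2$ of the boundary divisor, let
$\zeta_i$ be the coordinate on $B_i$ which takes the values
$0,1,\infty$ at the node, at $a_i'$ and at $a_i$. Put
\[
\Psi=\prod_{a\in\mathcal A\cap B_2}\zeta_2(a)\ \Big/
\prod_{a\in\mathcal A\cap B_1}\zeta_1(a).
\]

\begin{lemma}\label{lem:hartogs}
If $Z$ has no boundary divisor with classes $U_1-j\gamma$ and
$U_2+j\gamma$, $j>0$, then $\Psi$ is bounded near $z$.
\end{lemma}
\begin{proof}
On a nearby irreducible curve, let $\zeta$ be the coordinate taking
the values $0,1,\infty$ at $a_2,a_1',a_1$, and put $s=\zeta(a_2')$.
Then
\[
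s^{\mathcal A\cdot U_2}\Big/\prod_{a\in\mathcal A}\zeta(a)
\]
is a meromorphic function on $\Z$ near any point above $z$. On the
boundary divisor it restricts to $\Psi$, with $\zeta_1=\zeta$ and
$\zeta_2=s/\zeta$. We compute its order along the prime divisors of
$\Z$ through that point.

If the general cycle of such a divisor has a single component of
positive index, then $s$ and all $\zeta(a)$ are units. By (b), this
covers every divisor in the special fibre. Any other divisor is a
boundary divisor, with classes $U_1+j\gamma$ and $U_2-j\gamma$. The
order along it is $j(\mathcal A\cdot\gamma)$ times that of $s$, and
$j\ge0$ by hypothesis. As $\Z$ is normal, the function is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imag}(1)]
Let $R$ be the curve of index $0$ in the statement. Choose the main
components $C_1$ of $P$ and $C_2$ of $V$ so that the two given points
map to the same general point $y_0\in R$. Since $e(V)\ge3$, we can
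move $C_2$ so that it meets $C_1$ transversally at a point $y$, at a
small distance $u$ from $y_0$.

By Lemma \ref{lem:sum}, the curve glued at $y$ is a limit of the
boundary divisor of $P+V$. The limit value of $\Psi$ is obtained by
replacing each point of $\mathcal A$ on a bubble by the point where
that bubble is attached. It is comparable to
$u^{(k'-k)\mathcal A\cdot\gamma}$, which is unbounded as $u\to0$.
Apply Lemma \ref{lem:hartogs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imag}(2)]
Let $P_\theta$ be members of $P$ tending to the given general limit,
where $\theta$ is a general parameter on the limit family. Write $h_B$
and $h_P$ for the functions $h$ on $B$ and on $P_\theta$. If we glue
the two curves at an intersection point $y$, then
$\ord\Psi=(\mathcal A\cdot\gamma)(h_P(y)-h_B(y))$. So Lemmas
\ref{lem:hartogs} and \ref{lem:length} give
\begin{equation}\label{eq:inter}
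h_B(y)\le\mu(\mu+1)/2\qquad\text{for all }y\in B\cap P_\theta .
\end{equation}

Let $F$ be a local equation of the family $P_\theta$. Let $y(t)$ be a
point independent of $\theta$, with $y(0)$ on a rational curve of
index $0$. We claim that
\begin{equation}\label{eq:contact}
\ord F(y)\le\mu\,(\gamma\cdot P).
\end{equation}
This is clear if $\mu=0$, so let $\gamma^2\ge2$. By the genus formula,
a curve of class $\rho\gamma$ has multiplicity at most $\rho\gamma^2$
at each point. The main component misses $y(0)$, so the limit cycle
has multiplicity $m\le\gamma\cdot P$ there. Choose general coordinates
$(\xi,\eta)$ centred at $y(t)$. Then
$\ord F(y)=\sum_{j=1}^m\ord\eta_j$, where the $\eta_j$ are the
coordinates of the nearby points of $P_\theta\cap\{\xi=0\}$.

Let $\zeta$ be a coordinate on $P_\theta$ which reduces to a
coordinate on the main component, and equals $0$ and $\infty$ on
$\Gamma$. The $2$-form with a simple pole along $\Gamma$ pulls back to
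$c(t,\theta)\,d\theta\wedge d\zeta/\zeta$. Here $c$ is a unit, because
the main components cover $X_0$. Hence at the $j$th point the Jacobian
\[
\frac{\partial(\xi,\eta)}{\partial(\zeta,\theta)}
=\frac{\partial\xi}{\partial\zeta}\,\frac{d\eta_j}{d\theta}
\]
has order $0$. By Lemma \ref{lem:length}, the disc
$\ord(\zeta-\zeta_j)>\mu$ around this point maps into the coordinate
chart. Cauchy's estimate then gives
$\ord\partial\xi/\partial\zeta\ge-\mu$. So
$\ord\eta_j\le\ord d\eta_j/d\theta\le\mu$, which proves
\eqref{eq:contact}.

The generic value of $\ord F$ is a non-negative piecewise linear
function on the tree of $B$. Its outward slope on $\varepsilon$ is the
number of points of $B\cap P_\theta$ lying further out, minus
$k_\varepsilon(\gamma\cdot P)$. Follow the path from the root to a
vertex, and let $y$ be the last point at which a point of
$B\cap P_\theta$ branches off. If there is none, let $y$ be the root.

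By \eqref{eq:inter}, $h_B(y)\le\mu(\mu+1)/2$. Beyond $y$, the function
$\ord F+(\gamma\cdot P)h_B$ is constant. Since $\gamma\cdot P>0$,
\eqref{eq:contact} shows that $h_B$ increases there by at most $\mu$.
Hence $\max h_B\le\mu(\mu+3)/2\le2\mu^2$, and we conclude by
\eqref{eq:h}.
\end{proof}

\section{Concluding remarks}\label{sec:rem}
We close with three questions that this paper does not settle.

\begin{enumerate}
\item The full strength of the bound $10$ is used in Lemma
\ref{lem:key}, and to split off two line classes at the end of Section
\ref{sec:main}. A finer case analysis may lower it. The natural
guesses are index $1$ for Theorem \ref{thm:symp}, and index $2$ for
Theorem \ref{thm:alg} on very general blow-ups. Reaching them would
need a different idea, since Proposition \ref{prop:bubble} uses a
rigid piece and two free pieces at the same time.

\item In positive genus, the specialization to a cubic no longer
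controls the limits, because they may contain the cubic. We do not
know whether a bound independent of the genus exists.

\item Admissibility enters through Lemma \ref{lem:sum}. On a surface
with rational curves of index $0$, an evaluation map might factor
through a cover branched along them. It would be interesting to
classify the components in that case, starting with rational elliptic
surfaces.
\end{enumerate}

\end{document}
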